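\documentclass[letterpaper,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}{Example}
\newtheorem*{algI}{Algorithm I}
\newtheorem*{algD}{Algorithm D}

\begin{document}

\title{Polynomial-Time Soft-Decision Decoding\\ up to Capacity over Extension Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A deterministic polynomial-time algorithm is given that decodes every Reed-Solomon code of length $n$ up to list-decoding capacity in characteristic $p$, where $n^{1/s}\le p\le n$ and $s$ is any constant. Earlier decoders for arbitrary evaluation sets need $p$ to exceed the degree of the messages. The algorithm accepts soft information and approaches the optimal score threshold for every reliability matrix. For full-length codes over $\F_{p^s}$, we show that such soft-decision decoding is possible in polynomial time if and only if $s$ stays bounded. For Hermitian codes over fields of bounded extension degree, the same threshold is reached in time $\exp(O(n^{2/3}\log n))$.
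\end{abstract}

\section{Introduction}

Koetter and Vardy \cite{KV} turned the list decoder of Guruswami and Sudan \cite{GS} into a soft-decision decoder for Reed-Solomon codes, and Lee and O'Sullivan \cite{LO} worked out the method for Hermitian codes. These decoders find the codewords whose score exceeds a threshold of Johnson type. On hard decisions they correct a fraction $1-\sqrt{k/n}$ of errors in a Reed-Solomon code of dimension $k$, whereas the capacity is $1-k/n$. The basic question of the subject is how much of this difference an efficient decoder can recover.

Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCPZZ} recently recovered all of it over prime fields. They interpolate a differential equation for the message and solve it with Kopparty's algorithm \cite{Kopparty}. With the subsequent works \cite{Jeronimo,HKS,DKT}, the method covers all Reed-Solomon codes in characteristic $p\ge k$. This excludes the full-length codes of constant rate over large proper extension fields, beginning with $\F_{p^2}$, and it excludes Hermitian codes. The obstacle is that every $p$th power has derivative zero, so that the equation can have $\exp(\Omega(k/p))$ solutions. Some condition on $p$ is necessary, because lists can be superpolynomial in fixed characteristic \cite{GR,AGG,Zhu}. Capacity has been reached in small characteristic for specially constructed evaluation points, by Alrabiah, Goyal, and Guruswami and by Xing, Yuan, and Zhu; see \cite{XYZ}.

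In this work, we give a polynomial-time decoder up to capacity for arbitrary evaluation points whenever $p\le n\le p^s$ with $s$ fixed. It is a soft-decision decoder, and its threshold is optimal up to $\eps n$ for each reliability matrix. The condition on $p$ cannot be weakened. The decoder also applies to Hermitian codes, but there our time bound is only subexponential.

The decoder descends the chain $K\supset K^p\supset K^{p^2}\supset\cdots$ of subfields of the function field. On each subfield it returns to the received data and interpolates further differential equations, which constrain the functions that acted as constants before. These equations have to be found on the solution variety of the earlier ones. That variety has bounded dimension, but its degree grows with $n$ and we have no control of its singularities. Our main tool is an interpolation theorem in which the required order of differentiation depends on neither.

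The use of unknown derivatives as weighted interpolation variables, and the saving obtained from a shift of their weights, are due to \cite{BCPZZ}. The harmonic sum that governs the saving also appears in Demailly's work on jet differentials \cite{Demailly}. Our dimension count combines leading exponents with the Brunn-Minkowski inequality, in the spirit of \cite{KK}. Repeated interpolation modulo known relations is used, in a different setting, in the decoders described in \cite{XYZ}. Our termination argument uses a form of Kolchin's dimension polynomial \cite{Kolchin}, and the final pruning follows Jeronimo \cite{Jeronimo}.

Section 2 fixes the notation, and Section 3 states the main theorem. Interpolation is treated in Section 4 and root finding in Section 5. The complexity analysis in Section 6 completes the proof. Section 7 gives the lower bound. We use \cite{Stichtenoth} for function fields and \cite{Matsumura} for differentials and separability.

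\section{Preliminaries}

\subsection{Reed-Solomon and Hermitian codes}

Let $\F$ be a finite field of characteristic $p$. We treat two cases together.
\begin{itemize}
\item In the Reed-Solomon case, $R=\F[x]$ and $P_1,\dots,P_n$ are distinct elements of $\F$. Put $g=\rho=0$.
\item In the Hermitian case, $\F\supset\F_{q^2}$ and $R=\F[x,y]$ with $y^q+y=x^{q+1}$. The $P_i$ are the $n=q^3$ affine points of this curve over $\F_{q^2}$. Put $g=q(q-1)/2$ and $\rho=q^2$.
\end{itemize}
Let $K$ be the quotient field of $R$. It has genus $g\le n$. The local ring at $P_i$ is denoted by $\calO_i$, and $x-x(P_i)$ is a uniformizing parameter of it. For $f\in R$, let $\deg f$ be the pole order at infinity, and let $\calL(u)=\{f\in R\mid\deg f\le u\}$. For an integer $u\ge0$ we have $u+1-g\le\dim\calL(u)\le u+1$. A nonzero $f\in R$ has at most $\deg f$ zeros, counted with multiplicity. For $u<n$, the code $C_u$ consists of the vectors $(f(P_1),\dots,f(P_n))$ with $f\in\calL(u)$. We identify a codeword with its function $f$.

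\subsection{Hasse derivatives}

There is a unique $\F$-algebra homomorphism $\theta:K\to K[[T]]$ with $\theta(x)=x+T$ and $\theta(f)\equiv f\bmod T$. The Hasse derivatives are defined by $\theta(f)=\sum_\nu f^{[\nu]}T^\nu$. In the Hermitian case,
\[
\theta(y)=y+\sum_{i\ge0}(-1)^i(x^qT+xT^q+T^{q+1})^{q^i}.
\]
Hence in both cases the Hasse derivatives preserve $R$ and each $\calO_i$. If $T$ is given degree $-\rho$, then $\theta$ does not raise the degree of $x$ or $y$. Therefore
\begin{equation}\label{eq:deg}
\deg f^{[\nu]}\le\deg f+\nu\rho\qquad(f\in R).
\end{equation}

A \emph{level} is a power $N$ of $p$. At level $N$ we work over the field $E=K^N$ of $N$th powers. It contains $\F$ and $\tau=x^N$, and it carries the derivation $\partial(h^N)=(h^{[1]})^N$, for which $\partial\tau=1$. Every $f\in K$ has a unique expression $f=\sum_{i<N}c_ix^i$ with $c_i\in E$. We write $c(f)\in E^N$ for the column vector of these coordinates. Let $G_N$ be the $N\times N$ matrix with entry $\binom it x^{i-t}$ in row $t$ and column $i$. Its inverse has entries $\binom it(-x)^{i-t}$.

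\begin{lem}\label{lem:block}
For $0\le l<p$,
\[
\bigl(f^{[lN+t]}\bigr)_{0\le t<N}=\frac1{l!}\,G_N\,\partial^lc(f).
\]
\end{lem}

\begin{IEEEproof}
For $l<p$, the $l$th ordinary derivative of $h$ is $l!\,h^{[l]}$. Raising $\theta(h)$ to the $N$th power gives $\theta(c_i)\equiv\sum_{l<p}(\partial^lc_i/l!)T^{lN}\bmod T^{pN}$. Now compare coefficients in $\theta(f)=\sum_{i<N}\theta(c_i)(x+T)^i$.
\end{IEEEproof}

\subsection{Computing in a bounded number of variables}\label{sec:comp}

Throughout, $p\le n\le p^s$. A quantity is \emph{bounded} if it has an upper bound depending only on $s$ and on the parameters $\eps,\ell$ of the next section. Implied constants have the same dependence. Polynomial time means $(n\log|\F|)^{O(1)}$ bit operations.

We use the following standard facts \cite{Dube,Chistov,Grigoriev}. Suppose an ideal over $\F$ in a bounded number of variables is given by generators of degree $n^{O(1)}$. Then its Gr\"obner bases, elimination ideals, and minimal primes can be computed in deterministic polynomial time. The output has degree $n^{O(1)}$, independently of $\F$. Here $p\le n$ is used to factor polynomials deterministically.

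The same facts apply over $E$ or $K$ and to localizations at one element: one adds variables for the generators of the field and for the inverse. Linear algebra of size $n^{O(1)}$ over these function fields also takes polynomial time.

\section{Algebraic soft-decision decoding}

A \emph{reliability matrix} $\Pi=[\pi_{i\gamma}]$ has nonnegative rational entries with $\sum_{\gamma\in\F}\pi_{i\gamma}\le1$ for $1\le i\le n$. It is given by its nonzero entries. Put
\[
\score_\Pi(f)=\sum_{i=1}^n\pi_{i,f(P_i)},\qquad
\Theta_u(\Pi)=\max_{|I|=u}\ \sum_{i\in I}\max_{\gamma}\pi_{i\gamma},
\]
where $I$ ranges over sets of positions.

No efficient decoder can list all codewords down to a score much below $\Theta_u(\Pi)$. Indeed, let $0\le t\le u-2g$. By the Riemann-Roch theorem we may prescribe the most plausible symbols at the $u-2g-t$ most reliable positions. This leaves at least $|\F|^t$ codewords, each with score at least $\Theta_u(\Pi)-2g-t$.

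The limiting guarantee of the Koetter-Vardy decoder is the threshold $(u\sum_{i,\gamma}\pi_{i\gamma}^2)^{1/2}$. By the Cauchy-Schwarz inequality this is at least $\Theta_u(\Pi)$. For hard decisions the two thresholds are $\sqrt{un}$ and $u$.

\begin{thm}\label{thm:main}
Fix an integer $s\ge1$ and a rational number $0<\eps\le1$. There are a constant $C$ and a deterministic algorithm that, given a code $C_u$ with $p\le n\le p^s$ and a reliability matrix $\Pi$, finds all codewords $f$ with
\[
\score_\Pi(f)\ge\Theta_u(\Pi)+\eps n.
\]
Apart from the cost of reading $\Pi$ and of arithmetic with its entries, the running time is at most
\begin{itemize}
\item[(a)] $(n\log_2|\F|)^C$ for a Reed-Solomon code with arbitrary evaluation points,
\item[(b)] $n^{Cq^2}=\exp(O(n^{2/3}\log n))$ for a Hermitian code over $\F_{q^2}$.
\end{itemize}
\end{thm}

\begin{cor}
For fixed $s$ and $\eps$, every Reed-Solomon code of length $n$ and dimension $k$ with $p\le n\le p^s$ can be list decoded from $n-k-\eps n$ errors in deterministic polynomial time.
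\end{cor}

The theorem reduces to list recovery. The sets $S_i=\{\gamma\mid\pi_{i\gamma}\ge\eps/2\}$ have at most $2/\eps$ elements. If $f(P_i)\in S_i$ at exactly $t$ positions, then
\[
\score_\Pi(f)\le\Theta_u(\Pi)+\max(t-u,0)+\eps n/2.
\]
So every codeword to be found has $t\ge u+\eps n/2$. We now rename $\eps/2$ as $\eps$ and fix sets $S_i\subset\F$ with $|S_i|\le\ell$. A \emph{solution} is a function $f\in\calL(u)$ with $f(P_i)\in S_i$ for at least $u+\eps n$ positions. It suffices to compute a list containing all solutions, and we may assume $u+\eps n\le n$.

\begin{ex}
Let $p$ be odd. Take the Reed-Solomon code of length $n=p^2$ over $\F_{p^2}$ with $u=(n-1)/2$, and put reliability $1/3$ on each of $0,1,-1$ at every position. The codewords $f=(x+\gamma)^u$, $\gamma\in\F$, have score $n/3$. This lies between $\Theta_u(\Pi)\approx n/6$ and the Koetter-Vardy threshold, which is about $n/\sqrt6$. They all satisfy $ff''=3(f')^2$. But so does $(x+\gamma)^{(p-1)/2}h(x^p)$ for every polynomial $h$ of degree at most $(p-1)/2$. Thus this equation leaves more than $n^{\sqrt n/2}$ candidates.
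\end{ex}

\section{An interpolation algorithm}\label{sec:interp}

\subsection{Weighted sequences}

Let $A$ be a domain generated as a $K$-algebra by $\beta$ elements, and let $A[z]=A[z_1,\dots,z_M]$. A \emph{weighted sequence} consists of elements $\zeta_0,\dots,\zeta_J\in A[z]$, integers $0=w(0)\le w(1)\le\dots\le w(J)$, and indices $1\le\nu_1<\dots<\nu_M\le J$ with the following properties.
\begin{itemize}
\item[(W1)] For each $j$, we have $\zeta_{\nu_j}=z_j$ and $w(\nu_j)>w(\nu_j-1)$.
\item[(W2)] If $z_j$ has weight $w_j=w(\nu_j)$ and $A$ has weight zero, then $\zeta_\nu$ has weighted degree at most $w(\nu)$.
\end{itemize}
The $w_j$ are distinct positive integers. A $K$-algebra homomorphism $\phi:A[z]\to K$ \emph{represents} $f$ if $\phi(\zeta_\nu)=f^{[\nu]}$ for all $\nu\le J$. In the application, $A$ records the equations already found and the $z_j$ are the derivatives that are still free. Put
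\[
H=\sum_{j=1}^M\frac1{w_j},\qquad\delta=\frac\eps{11},\qquad\lambda=\lceil2/\delta\rceil+1,\qquad
H_0(\beta)=\frac4\delta\ln\frac{9\ell\lambda^\beta}\delta.
\]

\begin{prop}\label{prop:interp}
If $H\ge H_0(\beta)$ and $J\rho\le\eps n/2$, then there is a nonzero $Q\in A[z]$ such that $\phi(Q)=0$ whenever $\phi$ represents a solution.
\end{prop}

Note that $H_0$ does not depend on $J$, on the relations defining $A$, or on the coefficients of the $\zeta_\nu$. The proof occupies the rest of this section, and we assume the two hypotheses from now on.

\subsection{The interpolation space}

A formal monomial $\prod\zeta_\nu^{e_\nu}$ has degree $\sum e_\nu$ and weight $\sum w(\nu)e_\nu$. Let $U(D,W)\subset A[z]$ be the $K$-span of the monomials of degree at most $D$ and weight at most $W$. Put
\[
\kappa=\frac H{M+1}<1,\qquad\omega=\sum_jw_j,\qquad V_0=\frac{2M\omega}\kappa,\qquad U_V=U(2\kappa V,V).
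\]
Given $V\ge V_0$, let $W=(\lambda-1)V/(1-\delta\kappa)$. Then
\begin{equation}\label{eq:par}
2V\le\delta W,\qquad M+\omega\le\delta\kappa W/2,\qquad(V+\omega)^M\le2V^M.
\end{equation}
Write $|\alpha|=\sum\alpha_j$ and $w\cdot\alpha=\sum w_j\alpha_j$. Define
\[
Y=\bigl\{\alpha\in\mathbb Z_{\ge0}^M\bigm| w\cdot\alpha\le W+\omega,\ \ \bigl||\alpha|-\kappa W\bigr|\le\delta\kappa W/2+M\bigr\},
\qquad U^*=\sum_{\alpha\in Y}z^\alpha U_V.
\]
We cannot estimate the dimensions of these spaces accurately, but we can compare them.

\begin{lem}\label{lem:BM}
We have $\dim_KU^*\ge\Gamma\lambda^M\dim_KU_V$, where $\Gamma=\frac12e^{\delta H/4}\ge1$.
\end{lem}

\begin{IEEEproof}
The simplex $\{\xi\in\mathbb R_{\ge0}^M\mid w\cdot\xi\le W\}$ has volume $vW^M$, where $v=(M!\prod w_j)^{-1}$. Let $\xi$ be uniformly distributed on it. The variables $w_j\xi_j/W$ have mean $1/(M+1)$, variance at most $1/(M+1)^2$, and negative covariances. Since $\sum w_j^{-2}\le2$, the sum $|\xi|$ has mean $\kappa W$ and variance at most $2(\kappa W/H)^2$. Let $\mathcal P$ be the part of the simplex where $\bigl||\xi|-\kappa W\bigr|\le\delta\kappa W/2$. As $\delta H\ge4$, Chebyshev's inequality gives $\vol\mathcal P\ge vW^M/2$.

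Let $X$ be a nonempty set of exponents $\alpha\in\mathbb Z_{\ge0}^M$ with $w\cdot\alpha\le V$. The set $X+[0,1)^M$ lies in the simplex of weight $V+\omega$, so $|X|\le2vV^M$. Since $\kappa M\ge H/2$,
\[
\vol\mathcal P\ge\tfrac14(1-\delta\kappa)^{-M}(\lambda-1)^M|X|\ge\Gamma^2(\lambda-1)^M|X|.
\]
Rounding down a point of $\mathcal P+[0,1)^M$ gives a point of $Y$. Hence $X+Y+[0,1)^M$ contains $(X+[0,1)^M)+\mathcal P$. The Brunn-Minkowski inequality \cite{Gardner} says that $\vol^{1/M}$ is superadditive under sums of such sets. Together with the arithmetic-geometric mean inequality, it gives
\begin{equation}\label{eq:sum}
|X+Y|\ge|X|\bigl(1+(\lambda-1)\Gamma^{2/M}\bigr)^M\ge|X|\lambda^M\Gamma^{2(\lambda-1)/\lambda}\ge\Gamma\lambda^M|X|.
\end{equation}

Fix a monomial order on the $z^\alpha$. For a finite-dimensional $K$-space $U\subset A[z]$, consider the elements of $U$ that have no monomial above $z^\alpha$. Let $e_U(\alpha)$ be the dimension of the space of their coefficients at $z^\alpha$. Then $\dim U=\sum_\alpha e_U(\alpha)$. By (W2), the sets $X_i=\{\alpha\mid e_{U_V}(\alpha)\ge i\}$, $i\ge1$, consist of exponents of weight at most $V$. Multiplication by monomials in $z$ shows that $e_{U^*}\ge i$ on $X_i+Y$. Therefore \eqref{eq:sum} gives
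\[
\dim U^*\ge\sum_{i\ge1}|X_i+Y|\ge\Gamma\lambda^M\sum_{i\ge1}|X_i|=\Gamma\lambda^M\dim U_V.
\]
\end{IEEEproof}

\begin{lem}\label{lem:scale}
Suppose the $\zeta_\nu$ have degree at most $\Delta\ge1$ in the generators of $A$. For some integer $0\le i\le\log_2\bigl((3\Delta V_0)^\beta(2V_0)^M\bigr)$, the number $V=\lambda^iV_0$ satisfies
\begin{equation}\label{eq:scale}
\dim U_{\lambda V}\le2\lambda^{M+\beta}\dim U_V.
\end{equation}
\end{lem}

\begin{IEEEproof}
Counting monomials in $z$ and the generators gives $1\le\dim U_V\le(3\Delta V)^\beta(2V)^M$. If \eqref{eq:scale} fails for $V_0,\dots,\lambda^{i-1}V_0$, then
\[
(2\lambda^{M+\beta})^i\le\dim U_{\lambda^iV_0}\le(3\Delta V_0)^\beta(2V_0)^M\lambda^{i(M+\beta)}.
\]
This bounds $i$ as stated.
\end{IEEEproof}

\subsection{The local conditions}

Call a formal monomial $\sigma$ \emph{admissible} if it is the product of some $z^\alpha$, $\alpha\in Y$, with a monomial of degree at most $2\kappa V$ and weight at most $V$. The admissible monomials span $U^*$. Put
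\[
D=(1+2\delta)\kappa W,\qquad\mu=\lceil(1-2\delta)\kappa W\rceil.
\]
By \eqref{eq:par}, admissible monomials have degree at most $D$, and $\mu\le\kappa W$. Also $D\le2\kappa\lambda V$, because $(1+2\delta)/(1-\delta)\le2$.

Fix a position $i$ and a symbol $\gamma\in S_i$, and let $t=x-x(P_i)$. Define $\eta_0,\dots,\eta_J\in A[z]$ recursively by
\begin{equation}\label{eq:shift}
\zeta_0=\gamma+t\eta_0,\qquad\zeta_\nu=\eta_{\nu-1}+t\eta_\nu\quad(\nu\ge1).
\end{equation}
Let $I_{i\gamma}$ be $t^\mu$ times the $\calO_i$-span of the monomials of degree at most $D$ in the $\eta_\nu$.

\begin{lem}\label{lem:local}
On the $\calO_i$-span of the admissible monomials, membership in $I_{i\gamma}$ amounts to at most $\mu\dim_KU_{\lambda V}$ linear conditions over $\F$. If $Q\in I_{i\gamma}$ and $\phi$ represents a function $f\in R$ with $f(P_i)=\gamma$, then $\phi(Q)\in t^\mu\calO_i$.
\end{lem}

\begin{IEEEproof}
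Give $\eta_\nu$ the weight $w(\nu)$. Let $\mathcal M$ be the $\calO_i$-span of the monomials in the $\eta_\nu$ of degree at most $D$ and weight at most $\lambda V$. Each $\eta_\nu$ is a $K$-linear combination of $1,\zeta_0,\dots,\zeta_\nu$, and $w$ is nondecreasing. Hence $\mathcal M\subset U_{\lambda V}$. So $\mathcal M$ is free of rank at most $\dim U_{\lambda V}$, and $\dim_\F\mathcal M/t^\mu\mathcal M\le\mu\dim U_{\lambda V}$.

Expand an admissible monomial $\sigma$, with factor $z^\alpha$, by \eqref{eq:shift}. No substitution raises the degree or the weight. The terms carrying $t^e$ with $e\ge\mu$ lie in $I_{i\gamma}$. In a term with $e<\mu$, at least $|\alpha|-e$ factors $z_j$ have been replaced by $\eta_{\nu_j-1}$. By (W1) and \eqref{eq:par}, the weight has dropped by at least
\[
|\alpha|-e\ge\tfrac32\delta\kappa W-M\ge\delta\kappa W+\omega.
\]
The remaining weight is at most $V+(1-\delta\kappa)W=\lambda V$. Thus $\sigma\in\mathcal M+I_{i\gamma}$. Since $t^\mu\mathcal M\subset I_{i\gamma}$, the first assertion follows.

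For the second, write $f=\gamma+th$ with $h\in\calO_i$. Then $f^{[\nu]}=h^{[\nu-1]}+th^{[\nu]}$ for $\nu\ge1$. Comparison with \eqref{eq:shift} gives $\phi(\eta_\nu)=h^{[\nu]}\in\calO_i$ for all $\nu$.
\end{IEEEproof}

\subsection{Finding the $Q$-polynomial}

\begin{algI}
The input is a weighted sequence satisfying the hypotheses of Proposition \ref{prop:interp}.
\begin{itemize}
\item[I1.] Find the first $V$ among $V_0,\lambda V_0,\lambda^2V_0,\dots$ that satisfies \eqref{eq:scale}.
\item[I2.] Choose a $K$-basis $\mathcal B$ of $U^*$ among the admissible monomials.
\item[I3.] Output a nonzero $Q=\sum_{\sigma\in\mathcal B}r_\sigma\sigma$, with $r_\sigma\in\calL(\lfloor\delta\kappa Wn\rfloor)$, that lies in $I_{i\gamma}$ for all $i$ and all $\gamma\in S_i$.
\end{itemize}
\end{algI}

\begin{IEEEproof}[Proof of Proposition \ref{prop:interp}]
Lemmas \ref{lem:BM} and \ref{lem:scale} and the choice of $H_0$ give
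\[
|\mathcal B|\ge\frac\Gamma{2\lambda^\beta}\dim U_{\lambda V}>\frac{2\ell}\delta\dim U_{\lambda V}.
\]
As $g\le n$ and $\delta\kappa W\ge2$, each $r_\sigma$ ranges over a space of dimension at least $\delta\kappa Wn/2$. So step I3 has more than $n\ell\kappa W\dim U_{\lambda V}$ unknowns. By Lemma \ref{lem:local} it has at most that many conditions. A nontrivial choice of the $r_\sigma$ therefore exists, and $Q\ne0$ because $\mathcal B$ is linearly independent.

Let $\phi$ represent a solution. By \eqref{eq:deg}, $\phi(Q)$ is an element of $R$ of degree at most
\[
\delta\kappa Wn+D(u+\eps n/2)\le\kappa W(u+\eps n/2+3\delta n).
\]
By Lemma \ref{lem:local}, it has at least $\mu(u+\eps n)\ge\kappa W(u+\eps n-2\delta n)$ zeros, counted with multiplicity. Since $5\delta<\eps/2$, we get $\phi(Q)=0$.
\end{IEEEproof}

\section{A root-finding algorithm}

\subsection{Frames and charts}

Fix a level $N$. The vector $c(f)$ has many entries, and we describe it by a few parameters. A \emph{frame} with $b$ parameters $a$ consists of a $b\times N$ matrix $\Lambda$ over $\F$, a nonzero $\chi\in E[a]$, and a vector $\Phi\in E[a,1/\chi]^N$. It \emph{covers} $f$ if
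\[
\chi(\Lambda c(f))\ne0\quad\text{and}\quad\Phi(\Lambda c(f))=c(f).
\]

A \emph{chart} of order $j$ for this frame is an $E$-algebra $B$ generated by the entries of $b$-tuples $a_0,\dots,a_j$ and the inverse of one polynomial in them, such that $\chi(a_0)$ is invertible and $\Lambda\Phi(a_0)=a_0$. A function $f$ \emph{lies on} $B$ if the frame covers $f$ and there is an $E$-algebra homomorphism $\phi_f:B\to E$ with $\phi_f(a_i)=\partial^i\Lambda c(f)$ for $i\le j$. The chart is \emph{regular of rank} $r$ if $B$ is a domain and the following hold.
\begin{itemize}
\item[(R1)] There is a derivation $\partial_0$ of $B$ that extends $\partial$ and satisfies $\partial_0a_i=a_{i+1}$ for $i<j$.
\item[(R2)] The module $\Omega_{B/E}/\langle da_0,\dots,da_{j-1}\rangle$ is free of rank $r$.
\end{itemize}
Clearly $r\le b$. The \emph{excess} of a regular chart is $\dim B-r(j+1)$, where $\dim$ is the Krull dimension.

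\begin{lem}\label{lem:subdivide}
Given a chart $B$, one can compute finitely many regular charts of the same order, each a localization of a quotient of $B$, such that every $f$ on $B$ lies on one of them.
\end{lem}

\begin{IEEEproof}
Passing to the quotients by the minimal primes, we may assume that $B$ is a domain. Let $\psi$ run through its defining polynomials, and let $\psi^\partial$ be obtained by differentiating the coefficients of $\psi$. Consider the linear system
\[
\psi^\partial+\sum_{i<j}\frac{\partial\psi}{\partial a_i}\cdot a_{i+1}+\frac{\partial\psi}{\partial a_j}\cdot\xi=0
\]
over $B$. A vector $\xi\in B^b$ satisfying it defines $\partial_0$ by $\partial_0a_j=\xi$. The coefficient matrix of the system presents the module in (R2). For $f$ on $B$, the image of the system under $\phi_f$ is satisfied by $\xi=\partial^{j+1}\Lambda c(f)$.

Suppose the system is consistent over the quotient field of $B$. Let $h$ be a nonzero minor of maximal size of the coefficient matrix, with $h=1$ if this matrix is zero. Then $B[1/h]$ is regular by Cramer's rule, and we output it. If the system is inconsistent, let $h$ be a nonzero minor of maximal size of the augmented matrix. Its size exceeds the rank of the coefficient matrix, so $\phi_f(h)=0$ for all $f$ on $B$. In both cases we continue with $B/\langle h\rangle$, which is zero or has smaller dimension.
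\end{IEEEproof}

\begin{lem}\label{lem:excess}
Let $B$ be a regular chart with quotient field $L$. Then $\dim_L\Omega_{L/E}=\dim B$, and the excess of $B$ is nonnegative. Moreover $B_K=K\otimes_EB$ is a domain, and the $N$th power of each of its elements lies in $B$.
\end{lem}

\begin{IEEEproof}
Let $m=\dim B$. As $\F$ is perfect, $\Omega_{L/\F}$ has dimension $m+1$. The element $d\tau$ spans $\Omega_{E/\F}$, and it is nonzero in $\Omega_{L/\F}$ because $\partial_0\tau=1$. So $\Omega_{L/E}$ has dimension $m$.

Let $\Omega_i\subset\Omega_{L/E}$ be spanned by the entries of $da_0,\dots,da_i$, and let $\Omega_{-1}=0$. Since $\partial_0$ preserves $E$, it acts on $\Omega_{L/E}$ by $h\,dh'\mapsto(\partial_0h)\,dh'+h\,d(\partial_0h')$. This action induces $L$-linear surjections $\Omega_i/\Omega_{i-1}\to\Omega_{i+1}/\Omega_i$ for $0\le i<j$. The last quotient $\Omega_j/\Omega_{j-1}$ has dimension $r$. Hence $m\ge r(j+1)$.

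Finally $B_K=B[X]/\langle X^N-\tau\rangle$. Since $\partial_0\tau\ne0$, the element $\tau$ is not a $p$th power in $L$, and so $X^N-\tau$ is irreducible over $L$. The last assertion follows from $(\sum h_ix^i)^N=\sum h_i^N\tau^i$.
\end{IEEEproof}

\subsection{Higher derivatives on a chart}

Let $B$ be regular of order $j$ and rank $r$. Let $\partial_1,\dots,\partial_r$ be the $E$-derivations of $B$ dual to a basis of the module in (R2). They annihilate $a_0,\dots,a_{j-1}$. As the entries of $da_j$ generate that module, the $b\times r$ matrix with columns $\partial_ia_j$ has a left inverse over $B$.

Adjoin variables $v_{l,i}$ for $l\ge1$ and $1\le i\le r$. Extend $\partial$ from $E$ to $B[v]$ by
\[
\partial h=\partial_0h+\sum_iv_{1,i}\,\partial_ih\quad(h\in B),\qquad\partial v_{l,i}=v_{l+1,i}.
\]
Let the \emph{total order} of a monomial in $v$ be the sum of the first indices of its factors. By induction on $l\ge1$, for $h\in B$,
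\begin{equation}\label{eq:prolong}
\partial^lh=\sum_i(\partial_ih)\,v_{l,i}+\bigl(\text{terms of total order at most $l$ in the $v_{l',i}$ with $l'<l$}\bigr).
\end{equation}

Suppose $f$ lies on $B$. Then $\partial\circ\phi_f-\phi_f\circ\partial_0$ is an $E$-derivation from $B$ to $E$ that annihilates $a_0,\dots,a_{j-1}$. By (R2) it equals $\sum_i\xi_i\,\phi_f\circ\partial_i$ with $\xi_i\in E$. Setting $\phi_f(v_{l,i})=\partial^{l-1}\xi_i$ extends $\phi_f$ to a homomorphism that commutes with $\partial$. We extend it further, $K$-linearly, to $B_K[v]$. Define elements of $B_K[v]$ by
\begin{equation}\label{eq:zeta}
(\zeta_{lN+t})_{0\le t<N}=\frac1{l!}\,G_N\,\partial^l\Phi(a_0)\qquad(0\le l<p).
\end{equation}
By Lemma \ref{lem:block}, $\phi_f(\zeta_\nu)=f^{[\nu]}$ for all $\nu<pN$.

\subsection{Charts of positive rank}

Put $d(b,j)=\lceil\exp(3H_0(b(j+1)+2))\rceil$.

\begin{prop}\label{prop:refine}
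Let $B$ be regular of order $j$ and rank $r>0$, and let $d=d(b,j)$. Assume
\begin{equation}\label{eq:room}
j+d<p,\qquad(j+d+1)N\rho\le\eps n/2.
\end{equation}
Then one can compute regular charts of order $j+d$ such that every solution on $B$ lies on one of them. Each of them has rank less than $r$, or has rank $r$ and smaller excess than $B$.
\end{prop}

\begin{IEEEproof}
We first make the $\zeta_\nu$ with $\nu<(j+d+1)N$ into a weighted sequence. For $l\le j$, the vector $\partial^l\Phi(a_0)$ has entries in $B$. So $\zeta_\nu\in B_K$ for $\nu<(j+1)N$, and we set $w(\nu)=0$ for these $\nu$.

Let $Z$ be the $N\times r$ matrix with columns $G_N\partial_i(\partial^j\Phi(a_0))$. Since $\Lambda$ has constant entries, $\Lambda\partial^j\Phi(a_0)=a_j$. Thus $\Lambda G_N^{-1}Z$ has columns $\partial_ia_j$, and $Z$ has rank $r$. Let $t_1<\dots<t_r$ index the rows of $Z$ that are not in the span of the earlier rows over the quotient field of $B_K$. Let $h\ne0$ be the determinant of these rows, and put $A=B_K[1/h]$. This domain is generated over $K$ by $b(j+1)+2$ elements. Let $\iota(t)$ be the number of $i$ with $t_i\le t$. By Cramer's rule, row $t$ is an $A$-linear combination of the rows $t_1,\dots,t_{\iota(t)}$. For $1\le l\le d$, put
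\[
z_{l,i}=\zeta_{(j+l)N+t_i},\qquad w\bigl((j+l)N+t\bigr)=3rl-2r+\iota(t)\quad(0\le t<N).
\]
The function $w$ is nondecreasing and satisfies (W1).

Apply \eqref{eq:prolong} to the entries of $\partial^j\Phi(a_0)$. It shows that the $z_{l,i}$ arise from the $v_{l,i}$, $l\le d$, by an invertible block triangular substitution over $A$. Neither the substitution nor its inverse raises the total order. It follows that $\zeta_{(j+l)N+t}$ is an $A$-linear combination of $z_{l,1},\dots,z_{l,\iota(t)}$ and of monomials of total order at most $l$ in the $z_{l',i}$ with $l'<l$. Each $z_{l',i}$ has weight at most $3rl'-r$. So such a monomial has weight at most $3rl-2r$ if it has two or more factors. The same bound is clear if it has one factor or none. This proves (W2). Finally,
\[
H\ge\sum_{l=1}^d\frac r{3rl}\ge\frac{\ln d}3\ge H_0(b(j+1)+2).
\]

Let $Q$ be the output of Algorithm I. Choose $e\ge1$ with $h^{e-1}Q\in B_K[v]$, and put $Q^+=(h^eQ)^N$. By Lemma \ref{lem:excess}, this is a nonzero element of $B^+=B[v_{l,i}\mid l\le d]$. Let $f$ be a solution on $B$. Either $\phi_f(h)=0$, or $\phi_f$ extends to $A[z]$ and represents $f$. In both cases $\phi_f(Q^+)=0$.

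Put $a_{j+l}=\partial^la_j$. By \eqref{eq:prolong} and the left inverse noted above, $B[a_{j+1},\dots,a_{j+l}]=B[v_{l',i}\mid l'\le l]$ for every $l$. Hence $B^+$ is a chart of order $j+d$ and dimension $\dim B+rd$, on which $f$ lies. Its module in (R2) is generated by the $r$ differentials of $v_{d,1},\dots,v_{d,r}$. Apply Lemma \ref{lem:subdivide} to $B^+/\langle Q^+\rangle$. Each resulting chart has rank at most $r$ and dimension less than $\dim B+rd$. If its rank is $r$, its excess is less than $\dim B+rd-r(j+d+1)$, which is the excess of $B$.
\end{IEEEproof}

\subsection{Charts of rank zero}

On a chart of rank zero, $\partial$ leaves no derivative free. We then pass to the next level.

\begin{prop}\label{prop:descend}
Let $B$ be regular of order $j<p$, rank $0$, and dimension $m$. If $|\F|$ is large enough, one can compute a frame at level $pN$ with $m+1$ parameters, together with regular charts of order $j$, rank $0$, and smaller excess than $B$, such that every $f$ on $B$ is covered by the new frame or lies on one of these charts.
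\end{prop}

\begin{IEEEproof}
There are no variables $v$, so \eqref{eq:zeta} defines $\zeta_\nu\in B_K$ for all $\nu<pN$. Put $\Psi=G_{pN}^{-1}(\zeta_\nu)_\nu$. By Lemma \ref{lem:block} at level $pN$, the vector $\phi_f(\Psi)$ is the coordinate vector $c'(f)$ over $E'=K^{pN}$.

The entries of $a_i=\Lambda\partial^i\Phi(a_0)$, $i\le j$, are $K$-linear combinations of the $\Psi_\nu$. So the $\Psi_\nu$ generate the quotient field $L'$ of $B_K$ over $K$. By Lemma \ref{lem:excess} and base change, $\Omega_{L'/K}$ has dimension $m$. Choose $m$ of the $\Psi_\nu$ whose differentials form a basis. Then $L'$ is a finite separable extension, say of degree $e$, of the field they generate over $K$.

Two distinct embeddings of this extension into an algebraic closure agree on $\sum_\nu\gamma^\nu\Psi_\nu$ for fewer than $pN$ values of $\gamma$. If
\begin{equation}\label{eq:field}
|\F|>pNe^2,
\end{equation}
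then some $\gamma\in\F$ makes this sum a primitive element. We obtain an $(m+1)\times pN$ matrix $\Lambda'$ over $\F$ such that $a'=\Lambda'\Psi$ generates $L'$ over $K$. Hence there are polynomials $\chi'$ and $F_\nu$ over $K$ with
\begin{equation}\label{eq:param}
\chi'(a')\ne0,\qquad\chi'(a')\Psi_\nu=F_\nu(a')\quad\text{in }B_K.
\end{equation}
After multiplying by $(\chi')^{pN-1}$, we may assume that $\chi'$ has coefficients in $E'$.

Let $\pi:K\to E'$ be the $E'$-linear map that takes the coordinate at $x^0$, and apply it to polynomials coefficientwise. The new frame consists of $\Lambda'$, $\chi'$, and $\Phi'_\nu=\pi(F_\nu)/\chi'$. For $f$ on $B$, both $c'(f)$ and $\phi_f(a')=\Lambda'c'(f)$ have entries in $E'$. Applying $\phi_f$ and then $\pi$ to \eqref{eq:param} shows that the new frame covers $f$, unless $\phi_f(\chi'(a'))=0$.

The remaining functions lie on $B/\langle\chi'(a')^N\rangle$, to which we apply Lemma \ref{lem:subdivide}. The resulting charts have rank $0$ and dimension less than $m$.
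\end{IEEEproof}

\begin{ex}[continued]
At level $p$, the coordinates of $(x+\gamma)^u$ are constant multiples of $(\tau+\gamma^p)^{(p-1)/2}$. Each coordinate $c$ therefore satisfies $c\,\partial^2c=3(\partial c)^2$ with $\partial=d/d\tau$. This equation constrains the factor $h(x^p)$ that the first equation left free. Proposition \ref{prop:refine} at level $p$ derives equations of this kind from the sets $S_i$.
\end{ex}

\subsection{The last level}\label{sec:last}

Let $N_*=p^s$ in the Reed-Solomon case and $N_*=q$ in the Hermitian case. We list the solutions covered by a frame at level $N_*$ as follows.

\paragraph*{Reed-Solomon codes}
Since $N_*>u$, the vector $c(f)$ consists of the coefficients of $f$, and $a=\Lambda c(f)\in\F^b$. Clear the denominators in $\Phi(a)=c(f)$ to get $\tilde\chi(\tau,a)c(f)=F(\tau,a)$, with polynomials over $\F$ and $\tilde\chi(\tau,a)\ne0$. Take a power $\tau^l$ whose coefficient $\tilde\chi_l(a)$ is nonzero. Then $c(f)=F_l(a)/\tilde\chi_l(a)$. Thus for some $l$, the solution $f$ is a specialization of a known polynomial $\tilde f$ of degree at most $u$ in $x$ over the domain $B=\F[a,1/\tilde\chi_l]$. We try all $l$.

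Suppose that $\tilde f(P_i)$ equals an element of $S_i$ in $B$ for $u+1$ positions. Then Lagrange interpolation determines $\tilde f\in\F[x]$, and we output it. Otherwise the specialization giving a solution annihilates one of the nonzero elements $\tilde f(P_i)-\gamma$ with $\gamma\in S_i$. We repeat the step for the quotients of $B$ by the minimal primes over each of these at most $n\ell$ elements. The dimension drops each time, so the recursion has depth at most $b+1$.

\paragraph*{Hermitian codes}
By Lemma \ref{lem:block} and \eqref{eq:deg}, the entries of $c(f)$ lie in $R$ and have degree at most $u+q^3+q^2\le3q^3$. They are $q$th powers in $K$, hence $q$th powers of elements of $\calL(3q^2)$. The same holds for the entries of $a=\Lambda c(f)$. We try all such $a$, at most $|\F|^{b(3q^2+1)}$ in number, and compute the function with coordinates $\Phi(a)$.

\begin{algD}
The input is the code and the sets $S_i$. The output is the set of solutions.
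\begin{itemize}
\item[D1.] Set $N\leftarrow1$. Start with the frame $b=1$, $\Lambda=\chi=1$, $\Phi(a)=a$, which covers every function.
\item[D2.] For each frame at level $N$, apply Lemma \ref{lem:subdivide} to the chart $E[a,1/\chi]/\langle\Lambda\Phi(a)-a\rangle$ of order $0$.
\item[D3.] While a chart remains, replace it by the output of Proposition \ref{prop:refine} if its rank is positive, and by the output of Proposition \ref{prop:descend} otherwise. Collect the new frames.
\item[D4.] Set $N\leftarrow pN$. If $N<N_*$, return to step D2.
\item[D5.] List the candidates of each frame as above, and output those that are solutions.
\end{itemize}
\end{algD}

\section{Complexity Analysis}

We now prove Theorem \ref{thm:main}. Each step of Algorithm D retains every solution, provided that the hypotheses of the two propositions hold. It remains to verify these hypotheses and to bound the cost.

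First we bound the depth of the recursion. Fix a frame with $b$ parameters. Along a branch of step D3, the pair formed by the rank and the excess decreases lexicographically. A chart of order $j$ has excess between $0$ and $b(j+1)$, by Lemma \ref{lem:excess}. So within $b(j+1)+1$ steps the branch ends or the rank drops. Each step replaces the current order $j'$ by at most $j'+d(b,j')$, and the rank drops at most $b$ times. Hence the length of the branch, the orders of its charts, and the number of parameters of each new frame are bounded in terms of $b$, $\eps$, and $\ell$. There are at most $s$ levels below $N_*$, and the first has $b=1$. Therefore all these quantities are at most a constant $C_0=C_0(s,\eps,\ell)$.

We may assume $p>2(C_0+1)/\eps$. Otherwise $n\le p^s$ is bounded, and we find the solutions by interpolating through all choices of $u+1$ positions and symbols. Now all orders are less than $p$. The second condition in \eqref{eq:room} is trivial for Reed-Solomon codes. For Hermitian codes, $N\le q/p$ in step D3, so $(j+d+1)N\rho\le(C_0+1)n/p\le\eps n/2$.

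Next we consider Algorithm I on an input of degree $n^{O(1)}$. The quantities $\beta$, $M$, and $V_0$ are bounded, and $J=n^{O(1)}$. By Lemma \ref{lem:scale}, the numbers $V$, $W$, and $D$ are $n^{O(1)}$. There are too many formal monomials to list. However, each has degree $n^{O(1)}$ in a bounded number of variables, so their span has dimension $n^{O(1)}$. We build the spaces by the recursion
\[
U(D',W')=U(D'-1,W')+\sum_{w(\nu)\le W'}\zeta_\nu\,U(D'-1,W'-w(\nu)),
\]
keeping at each stage a basis that consists of monomials.

The modules $I_{i\gamma}$ are built in the same way. To select an $\calO_i$-basis from a generating set, start with a subset that is a $K$-basis. While some generator has a coordinate of negative valuation, exchange it for the corresponding basis element. Each exchange lowers the valuation of a determinant of degree $n^{O(1)}$, so there are polynomially many exchanges. Since only monomials are retained, their size does not build up. In step I3 we require the coordinates of $Q$ in these bases to lie in $\calO_i$. This is a linear system of polynomial size over $\F$.

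Now we consider the other operations. The derivation $\partial$ is given by fixed polynomials on the generators, after one common denominator is inverted. So the degrees in \eqref{eq:zeta} grow linearly in $l<p$. The change from $v$ to $z$ involves a bounded number of substitutions, and the powers taken have exponents $n^{O(1)}$. In Proposition \ref{prop:descend}, B\'ezout's inequality gives $e=n^{O(1)}$. The primitive element and the relations \eqref{eq:param} are then found by elimination and linear algebra in an extension of degree $e$. All remaining operations are minors and the operations of Section \ref{sec:comp}.

Thus each step takes polynomial time and turns data of degree $n^{O(1)}$ into $n^{O(1)}$ charts or frames of degree $n^{O(1)}$. As the depth is bounded, steps D1 to D4 take polynomial time in total.

The degree bounds do not depend on $\F$, and $|\F|\ge n^{1/s}$. So \eqref{eq:field} holds throughout if we replace $\F$ at the start by an extension of bounded degree. Such an extension can be constructed in polynomial time \cite{Shoup}. At the end we discard the functions that are not defined over the original field.

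Finally, by Section \ref{sec:last}, step D5 takes polynomial time for Reed-Solomon codes. For Hermitian codes the extended field has $n^{O(1)}$ elements, so step D5 takes time $n^{O(q^2)}$. This proves Theorem \ref{thm:main}.

\section{A lower bound}

Guruswami and Rudra \cite{GR} obtained large lists from polynomials with values in a subfield. Raising such polynomials to the power $(p-1)/2$ gives an obstruction whose gap does not depend on $p$.

\begin{prop}\label{prop:lower}
Let $|\F|=p^e$. Let $C_u$ be the full-length Reed-Solomon code over $\F$, or the Hermitian code with $q^2=p^e$, where $u=\lfloor2n/3\rfloor$. For some reliability matrix $\Pi$, at least $p^{2^{\lfloor e/2\rfloor}-1}$ codewords have score at least $\Theta_u(\Pi)+n/9$.
\end{prop}

\begin{IEEEproof}
Let $\mathcal E$ be the set of integers in $[0,p^e)$ whose $e$ digits in base $p$ lie in $\{0,1\}$. If $p=2$, require also that no two cyclically adjacent digits equal $1$. Then $|\mathcal E|\ge2^{\lfloor e/2\rfloor}$. The map $h\mapsto h^p\bmod(x^{p^e}-x)$ rotates the digits of the exponents, so it preserves the $\F$-span of the $x^i$ with $i\in\mathcal E$. It is semilinear and its $e$th iterate is the identity. By Galois descent it has $p^{|\mathcal E|}$ fixed points $h$ in this span. They take values in $\F_p$ on $\F$.

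If $p=2$, let $f=h$, which has degree at most $\frac23p^e$. If $p$ is odd, then $h$ has degree at most $(p^e-1)/(p-1)$, and we let $f=h^{(p-1)/2}$. Fewer than $p$ polynomials $h$ give the same $f$. In both cases $f$ has degree at most $\frac23p^e$ in $x$ and takes values in $\{0,1,-1\}$ on $\F$. So $f\in\calL(u)$ for either code. Put $\pi_{i\gamma}=1/3$ for $\gamma\in\{0,1,-1\}$ and $\pi_{i\gamma}=0$ otherwise. Every such $f$ has score $n/3$, while $\Theta_u(\Pi)\le2n/9$.
\end{IEEEproof}

Since $n\le p^{3e/2}$, this list is superpolynomial in $n$ when $e\to\infty$, whatever the size of $p$. Together with Theorem \ref{thm:main}, we get

\begin{cor}
Consider the full-length Reed-Solomon codes of all dimensions over a family of finite fields. They can be decoded to the threshold $\Theta_u(\Pi)+\eps n$ in polynomial time for every fixed $\eps>0$ if and only if the degrees of these fields over their prime fields are bounded.
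\end{cor}

\section{Conclusion}

Reed-Solomon codes can be soft-decision decoded up to capacity in polynomial time when the characteristic is only a fixed power of the length, and for full-length codes this condition is exact. The result is theoretical. The exponent $C$ comes from iterating an exponential function, and the algorithm is far from practical.

Two questions remain. The first is polynomial time for Hermitian codes over fields of bounded extension degree. Our descent stops at level $q$, because there each further derivative costs about $q\rho=n$ in pole order. The second concerns hard decisions. Proposition \ref{prop:lower} uses several symbols per position, and the superpolynomial lists of \cite{AGG} occur at a gap that shrinks as $p$ grows. We do not know whether hard-decision decoding at gap $\eps$ is possible in polynomial time as soon as $p$ exceeds a constant depending on $\eps$.

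\begin{thebibliography}{99}

\bibitem{AGG} O.~Alrabiah, R.~Goyal, and V.~Guruswami, ``Combinatorial limitations of list-decoding Reed-Solomon codes,'' arXiv:2611.07607.

\bibitem{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng, ``Algorithmic list decoding of Reed-Solomon codes up to capacity,'' arXiv:2609.08005.

\bibitem{Chistov} A.~L. Chistov, ``Algorithm of polynomial complexity for factoring polynomials and finding the components of varieties in subexponential time,'' \emph{Zap. Nauchn. Sem. LOMI}, vol.~137, pp.~124--188, 1984.

\bibitem{DKT} Dao, Kominers, and Thaler, preprint, 2026; result as quoted in arXiv:2612.20746.

\bibitem{Demailly} J.-P. Demailly, ``Holomorphic Morse inequalities and the Green-Griffiths-Lang conjecture,'' \emph{Pure Appl. Math. Q.}, vol.~7, 2011.

\bibitem{Dube} T.~W. Dub\'e, ``The structure of polynomial ideals and Gr\"obner bases,'' \emph{SIAM J. Comput.}, vol.~19, 1990.

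\bibitem{Gardner} R.~J. Gardner, ``The Brunn-Minkowski inequality,'' \emph{Bull. Amer. Math. Soc.}, vol.~39, 2002.

\bibitem{Grigoriev} D.~Yu. Grigor'ev, ``Factoring polynomials over a finite field and solving systems of algebraic equations,'' \emph{Zap. Nauchn. Sem. LOMI}, vol.~137, pp.~20--79, 1984.

\bibitem{GR} V.~Guruswami and A.~Rudra, ``Limits to list decoding Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{GS} V.~Guruswami and M.~Sudan, ``Improved decoding of Reed-Solomon and algebraic-geometry codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~45, 1999.

\bibitem{HKS} P.~Harsha, M.~Kumar, and R.~Saptharishi, ``Reed-Solomon codes at capacity: Algorithmic list-decoding and proximity gaps,'' arXiv:2610.08610.

\bibitem{Jeronimo} F.~G. Jeronimo, ``Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes,'' arXiv:2609.05870.

\bibitem{KK} K.~Kaveh and A.~G. Khovanskii, ``Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory,'' \emph{Ann. of Math.}, vol.~176, 2012.

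\bibitem{KV} R.~Koetter and A.~Vardy, ``Algebraic soft-decision decoding of Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~49, 2003.

\bibitem{Kolchin} E.~R. Kolchin, \emph{Differential Algebra and Algebraic Groups}. Academic Press, 1973.

\bibitem{Kopparty} S.~Kopparty, ``List-decoding multiplicity codes,'' \emph{Theory Comput.}, vol.~11, pp.~149--182, 2015.

\bibitem{LO} K.~Lee and M.~E. O'Sullivan, ``Algebraic soft-decision decoding of Hermitian codes,'' arXiv:0807.4995.

\bibitem{Matsumura} H.~Matsumura, \emph{Commutative Ring Theory}. Cambridge University Press, 1986.

\bibitem{Shoup} V.~Shoup, ``New algorithms for finding irreducible polynomials over finite fields,'' \emph{Math. Comp.}, vol.~54, 1990.

\bibitem{Stichtenoth} H.~Stichtenoth, \emph{Algebraic Function Fields and Codes}, 2nd~ed. Springer, 2009.

\bibitem{XYZ} C.~Xing, C.~Yuan, and R.~Zhu, ``Explicit one-point algebraic geometry codes achieving list decoding capacity,'' arXiv:2612.40389.

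\bibitem{Zhu} M.~Zhu, ``Superpolynomial lists for Reed-Solomon codes over binary extension fields,'' arXiv:2610.15815.

\end{thebibliography}

\end{document}
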